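\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Is}{\operatorname{Is}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{$C^0$-rigidity of automorphisms of rigid geometric structures}
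\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a homeomorphism which is a $C^0$ limit of automorphisms of a rigid geometric structure of algebraic type is a smooth automorphism, and that the convergence is smooth. The same holds for $G$-structures of finite type and for Cartan geometries with closed structure group. This answers a question of Frances and Melnick, who treated parabolic geometries. We also show that the statement is false for arbitrary rigid structures. The proof studies how the sequence conjugates local Killing flows.
\end{abstract}

\maketitle

\section{Introduction and main results}

By a classical theorem of S.~Myers and N.~Steenrod \cite{MS}, the isometries of a Riemannian manifold form a closed subgroup of the homeomorphism group, and a Lie group in the $C^0$ (compact-open) topology. The automorphisms of any rigid geometric structure also form a Lie group, but the general theory provides this only in a topology that involves derivatives. C.~Frances and K.~Melnick \cite{FM} raised the question whether the $C^0$ topology suffices, and whether the group is closed in the homeomorphism group. They proved both statements for parabolic geometries. In this article we answer the question for the three usual notions of rigidity: Gromov's rigid structures, $G$-structures of finite type, and Cartan geometries.

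Let $M$ be a smooth $n$-manifold. We write $F^r(M)$ for the bundle of $r$-jets at $0$ of local diffeomorphisms $\R^n\to M$, and $D^r$ for its structure group. A local diffeomorphism $\psi$ of $M$ lifts to a map $\hat\psi$ of $F^r(M)$.

\begin{definition*}[Gromov \cite{Gr}]
A \emph{geometric structure} of order $r\geq1$ is a smooth $D^r$-equivariant map $\sigma:F^r(M)\to Z$ to a $D^r$-manifold $Z$. It is of \emph{algebraic type} if $Z$ is a smooth real algebraic variety and the action is algebraic. A \emph{local automorphism} is a diffeomorphism $\psi$ between open subsets of $M$ with $\sigma\circ\hat\psi=\sigma$. We denote the group of global automorphisms by $\Aut(M,\sigma)$.
\end{definition*}

Tensor fields, distributions and linear connections are of algebraic type, and so are finite collections of such objects. For $m\geq r$, taking the $(m-r)$-jet of $\sigma$ in a chart defines the prolongation $\sigma^m:F^m(M)\to J^{m-r}_0(\R^n,Z)$. It is of algebraic type if $\sigma$ is. Let $\Is^m(x)$ be the group of $m$-jets of diffeomorphisms that fix $x$ and preserve $\sigma^m$ over $x$. The structure is \emph{rigid} if for some $p\geq r$ the projection $\Is^{p+1}(x)\to\Is^p(x)$ is injective for all $x\in M$.

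Our main result is the following.

\begin{theorem}[$C^0$ rigidity of rigid structures]\label{thm:main}
Let $\sigma$ be a rigid geometric structure of algebraic type on $M$, and let $U\subseteq M$ be open. Let $\psi_k:U\to M$ be local automorphisms that converge in the $C^0$ topology to an injective map $\psi$. Then $\psi$ is a smooth local automorphism, and $\psi_k\to\psi$ in the $C^\infty$ topology.
\end{theorem}

We assume no compactness, completeness, analyticity or homogeneity. Since $M$ may be disconnected, the theorem also covers isomorphisms between two different manifolds.

\begin{corollary}\label{cor:lie}
If $M$ is connected and $\sigma$ is rigid and of algebraic type, then $\Aut(M,\sigma)$ is closed in $\Homeo(M)$ and is a Lie group in the $C^0$ topology.
\end{corollary}

Indeed, $\Aut(M,\sigma)$ is a Lie group in the $C^\infty$ topology \cite{Gr}, and by Theorem \ref{thm:main} the two topologies agree on it. In particular, an equicontinuous group of automorphisms of a closed connected manifold has compact closure in $\Aut(M,\sigma)$, so it preserves a smooth Riemannian metric.

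For the other two notions of rigidity no algebraicity is needed. Recall that a linear group $G$ is of \emph{finite type} if some prolongation $\g^{(j)}$ of its Lie algebra vanishes.

\begin{theorem}[$G$-structures and Cartan geometries]\label{thm:cartan}
Theorem \ref{thm:main} and Corollary \ref{cor:lie} also hold for
\begin{enumerate}
\item[(i)] $G$-structures, where $G\subseteq\GL_n(\R)$ is a closed subgroup of finite type;
\item[(ii)] Cartan geometries modeled on $(\g,P)$, where $\p$ contains no non-zero ideal of $\g$ and $\Ad:P\to\GL(\g)$ is a closed embedding.
\end{enumerate}
\end{theorem}

\begin{remark}
Closedness cannot be dropped. Let $P$ be a dense one-parameter subgroup of $\T^2\subset\operatorname{SO}(4)$. The flat $P$-structure on $\R^4$ has automorphism group $P\ltimes\R^4$, which is not closed in $\Homeo(\R^4)$.
\end{remark}

Some structures, such as many distributions, have a finite-dimensional symmetry algebra without being rigid in the above sense. We say that $\sigma$ is of \emph{finite type} if its algebra of formal Killing fields (see Section \ref{sec:proof}) is finite-dimensional at every point of a residual set. Rigid structures are of finite type. For this larger class we obtain the analog of the Eliashberg--Gromov theorem.

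\begin{theorem}\label{thm:finite}
Let $\sigma$ be of algebraic type and of finite type, and let $\psi_k$ and $\psi$ be as in Theorem \ref{thm:main}. Then on an open dense subset of $U$ the map $\psi$ is a smooth local automorphism and the convergence is $C^\infty$. In particular, $\Aut(M,\sigma)$ is $C^0$-closed in $\Diff(M)$.
\end{theorem}

Finally, for rigid structures that are not of algebraic type the answer to the question is negative.

\begin{theorem}\label{thm:example}
The torus $\T^6$ carries a real analytic rigid geometric structure whose automorphism group is not $C^0$-closed in $\Diff(\T^6)$ and is not a Lie group in the $C^0$ topology.
\end{theorem}

That automorphisms form a Lie group in some $C^m$ topology is due to E.~Ruh \cite{Ru} and S.~Sternberg \cite{St} for $G$-structures of finite type, and to M.~Gromov \cite{Gr} for rigid structures. The $C^0$ statement was established one geometry at a time. After \cite{MS}, K.~Nomizu \cite{No53} treated affine connections, and J.~Ferrand \cite{Fe} and R.~Schoen \cite{Sc} treated Riemannian conformal and strictly pseudoconvex CR structures. To our knowledge the most general earlier result is that of \cite{FM}. Effective parabolic geometries are the case of Theorem \ref{thm:cartan}(ii) in which $\g$ is semisimple and $P$ is parabolic.

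Our starting point is D.~Joksimovi\'c's proof of the $C^0$-rigidity of Poisson diffeomorphisms \cite{Jo}, which builds on \cite{OM}. There the derivatives of $\psi_k$ are never estimated. One looks instead at the conjugated flows $\psi_k^{-1}\varphi^t\psi_k$. They converge in the $C^0$ topology and their generators are known, so a statement on uniqueness of limits identifies the limit flow. We apply this idea with local Killing fields in place of Hamiltonians (Proposition \ref{prop:conj}). In \cite{Jo} the uniqueness comes from the energy-capacity inequality. Here it comes from finite-dimensionality, and by rescaling time it also bounds the generators. Conjugation does not detect automorphisms that commute with all Killing fields, and these need a separate argument (Proposition \ref{prop:exp}).

We also use standard tools from Gromov's theory, namely regular points and an invariant metric on a frame bundle; see \cite{Gr,Be,Ze}, and \cite{No60} for the Riemannian origin of the former. We include proofs in the form that we need. The example in Theorem \ref{thm:example} uses J.-C.~Yoccoz's idea of two interlaced Liouville frequencies \cite{Yo}.

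\subsection{Structures of infinite type and some open questions}

Our proofs do not apply to structures of infinite type. Symplectic, contact \cite{MSp} and Poisson \cite{Jo} structures are of this kind, and their automorphism groups are $C^0$-closed in $\Diff(M)$. Together with Theorem \ref{thm:finite}, this suggests the following.

\begin{question}
Is $\Aut(M,\sigma)$ $C^0$-closed in $\Diff(M)$ for every structure of algebraic type, for instance for every tensor field?
\end{question}

Complex structures show that finite type is not necessary for the conclusion of Theorem \ref{thm:main}.

\begin{question}
Does Theorem \ref{thm:main} hold for $G$-structures whenever $G$ is closed and $\g$ contains no real matrix of rank one?
\end{question}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:finite}}\label{sec:proof}

In this section $\sigma$ is of algebraic type and of finite type. We use the following standard facts about real algebraic groups (see e.g.~\cite[Ch.~3]{Zi}).
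\begin{itemize}
\item They have finitely many connected components.
\item Images of algebraic homomorphisms are closed.
\item Orbits of algebraic actions are locally closed, so orbit maps are open onto their images.
\item A unipotent algebraic group is the exponential of its Lie algebra.
\end{itemize}

We begin with Killing fields. Write $J^i=J^iTM$. Lifting vector fields identifies $J^i_x$ with $T_uF^i(M)$ for every frame $u$ over $x$. For $i\geq r$ put
\[K^i_x:=\ker d_u\sigma^i\subseteq J^i_x .\]
This is the space of $i$-jets of vector fields $X$ for which the Lie derivative $L_X\sigma$ has vanishing $(i-r)$-jet at $x$. Thus $K^i$ is the kernel of a vector bundle map, and the Lie algebra of $\Is^i(x)$ consists of the elements of $K^i_x$ that vanish at $x$. A \emph{Killing field} is a vector field with $L_X\sigma=0$. Its flow $\varphi^t_X$ consists of local automorphisms. The \emph{formal Killing fields} at $x$ are the elements of $K^\infty_x:=\varprojlim K^i_x$.

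The kernel of $K^{i+2}_x\to K^{i+1}_x$ consists of homogeneous polynomial vector fields whose partial derivatives lie in the kernel of $K^{i+1}_x\to K^i_x$. For a rigid structure these kernels therefore vanish for all $i\geq p$, so the structure is of finite type.

\begin{lemma}\label{lem:regular}
There is a dense set of points $x_0\in M$ with the following property. There are a connected open neighborhood $O$ of $x_0$ and integers $l>m>r$ such that the Lie algebra $\kk$ of Killing fields on $O$ satisfies:
\begin{enumerate}
\item[(a)] The map $X\mapsto j^{m-1}_xX$ is injective on $\kk$ for every $x\in O$. Every Killing field on a connected open subset of $O$ is the restriction of an element of $\kk$.
\item[(b)] $K^l$ is a vector bundle over $O$. For $x\in O$ and $i\in\{m-1,m,m+1\}$, the images of $K^l_x$ and of $K^{l+1}_x$ in $J^i_x$ are both equal to $\{j^i_xX\mid X\in\kk\}$.
\item[(c)] The center $\zz$ of $\kk$ spans a distribution of constant rank on $O$.
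\end{enumerate}
\end{lemma}

\begin{proof}
Let $K^{j,i}_x$ be the image of $K^j_x$ in $J^i_x$. Each of the functions $\dim K^j_x$ and $\dim K^{j,i}_x$ is locally constant on an open dense set. By Baire's theorem there is a dense set of points $x$ at which all of them are locally constant and $d:=\dim K^\infty_x$ is finite. Fix such a point, and choose $m>r$ so that $K^\infty_x\to J^{m-1}_x$ is injective.

For fixed $i$, the spaces $K^{j,i}_x$ decrease with $j$ and eventually equal the image of $K^\infty_x$. So there are $l>m$ and a ball $O$ around $x$ over which $K^l$ is a vector bundle and
\[R^i:=K^{l,i}=K^{l+1,i},\qquad i=m-1,m,m+1,\]
are vector bundles of rank $d$. The projections $R^{m+1}\to R^m\to R^{m-1}$ are isomorphisms.

Since $K^l$ has constant rank, we have $K^{l+1}\subseteq J^1K^l$. Hence $R^m\subseteq J^1R^{m-1}$ and $R^{m+1}\subseteq J^1R^m$. The first inclusion defines a connection on $R^{m-1}$. By the second, every element of $R^{m-1}$ extends to a local section whose covariant derivative has vanishing $1$-jet at the base point. So the connection is flat.

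The $1$-jets of a parallel section lie in $R^m\subseteq J^m$. Hence a parallel section has the form $j^{m-1}X$, and $X$ is a Killing field because $R^m\subseteq K^m$. Conversely, $j^{m-1}X$ is parallel for every local Killing field $X$. This proves (a) and (b). To obtain (c), take for $x_0$ a point of $O$ where the rank of $\zz$ is maximal, and shrink $O$. By (a) this does not change $\kk$. As $O$ was arbitrarily small, such points $x_0$ are dense.
\end{proof}

Fix $x_0,O,m,l$ as in Lemma \ref{lem:regular}, and fix a norm on $\kk$. For $u\in F^l(M)$ we denote its projection to $F^m(M)$ by $\bar u$.

\begin{lemma}\label{lem:jets}
\begin{enumerate}
\item[(a)] Let $u_0\in F^l(O)$ and $\varepsilon>0$. Then $u_0$ has a neighborhood $W$ with the following property: if $u,u'\in W$ and $\sigma^l(u)=\sigma^l(u')$, then $\bar u'=\hat\varphi^1_X(\bar u)$ for some $X\in\kk$ with $|X|<\varepsilon$.
\item[(b)] Two local automorphisms that are defined on a connected open subset of $O$ and have the same $m$-jet at one point coincide.
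\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:regular}(a), the lifts of the elements of $\kk$ span a foliation of $F^m(O)$ of dimension $\dim\kk$. In a small foliation box around $\bar u_0$, the plaque through any point $\bar u$ is contained in $\{\hat\varphi^1_X(\bar u)\mid |X|<\varepsilon\}$. By Lemma \ref{lem:regular}(b), the map $\sigma^l$ has constant rank over $O$, and paths in its level sets project to paths tangent to this foliation. The constant rank theorem gives a neighborhood $W$ that projects into the box and in which the level sets are connected.

(b) The set where the two $m$-jets agree is closed. So it suffices to show that a local automorphism $\gamma$ with $j^m_y\gamma=j^m_y\id$ at some $y\in O$ is the identity near $y$.

The elements of $\Is^l(z)$ with trivial $m$-jet form a unipotent algebraic group, with Lie algebra $N_z=\ker(K^l_z\to J^m_z)$. The spaces $N_z$ form a vector bundle over $O$. Choose a continuous section $\nu$ of it with $\exp\nu(y)=j^l_y\gamma$. The $l$-jet
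\[j^l_z\gamma\circ\exp(-\nu(z))\]
preserves $\sigma^l$, projects to $j^m_z\gamma$, and tends to the identity jet as $z\to y$. By (a), for $z$ near $y$ we get
\begin{equation}\label{eq:jets}
j^m_z\gamma=j^m_z\varphi^1_{X(z)}
\end{equation}
with $X(z)\in\kk$ and $X(z)\to0$ as $z\to y$.

By Lemma \ref{lem:regular}(a), the map $\Phi(z,X)=j^{m-1}_z\varphi^1_X$ is an embedding near $(y,0)$. Hence $X(z)$ is smooth in $z$. Differentiate the identity $j^{m-1}_z\gamma=\Phi(z,X(z))$. By \eqref{eq:jets}, the derivative of the left side equals $\partial_z\Phi$ at $(z,X(z))$. Thus $\partial_X\Phi\circ dX=0$, and so $dX=0$. It follows that $X\equiv0$ and $\gamma=\id$ near $y$.
\end{proof}

Now let $V\subseteq O$ be an open neighborhood of $x_0$, and let $\gamma_k:V\to M$ be local automorphisms that converge to the identity in the $C^0$ topology. Fix an open ball $B$ around $x_0$ with compact closure in $V$. For large $k$ we have $\gamma_k(\bar B)\subset O$. By Lemma \ref{lem:regular}(a) there is then a linear map $A_k:\kk\to\kk$ with
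\[\gamma_k^*X=A_kX\quad\text{on }B.\]
The next statement is the counterpart of the result on conjugated flows in \cite{Jo}.

\begin{proposition}\label{prop:conj}
The maps $A_k$ converge to the identity of $\kk$.
\end{proposition}

\begin{proof}
We first show that limits are unique. Suppose that, along a subsequence, $X_k\to X$ and $A_kX_k\to Y$ in $\kk$. Let $y\in B$. For small $|t|$, uniformly in $k$, the trajectory of $A_kX_k$ through $y$ stays in a compact subset of $B$, and
\[\gamma_k\big(\varphi^t_{A_kX_k}(y)\big)=\varphi^t_{X_k}\big(\gamma_k(y)\big).\]
Since $\gamma_k\to\id$ uniformly on $\bar B$, we obtain $\varphi^t_Y(y)=\varphi^t_X(y)$ in the limit. Hence $X=Y$.

If the sequence $A_k$ were unbounded, we could find, along a subsequence, $X_k\to0$ such that $A_kX_k$ converges to a unit vector. This contradicts the previous paragraph. So the sequence is bounded. Taking $X_k$ constant shows that its only limit point is the identity.
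\end{proof}

We can now describe all automorphisms that are $C^0$-close to the identity near $x_0$.

\begin{proposition}\label{prop:exp}
There is a neighborhood $V'$ of $x_0$, independent of the sequence $\gamma_k$, such that for large $k$
\[\gamma_k=\varphi^1_{X_k}\ \text{ on }V',\qquad\text{where }X_k\in\kk\text{ and }X_k\to0 .\]
\end{proposition}

\begin{proof}
We will twice replace $\gamma_k$ by $\varphi^{-1}_{Y_k}\circ\gamma_k$, where $Y_k\to0$ in $\kk$. The new maps are defined on a fixed neighborhood of $\bar B$ and still converge to the identity. These replacements are harmless. By the Baker--Campbell--Hausdorff formula, a product of two time-one maps of small elements of $\kk$ is the time-one map of a small element, on a slightly smaller domain.

\smallskip
\emph{Step 1: we may assume $\gamma_k(x_0)=x_0$.} Fix $u_0\in F^l(M)$ over $x_0$, and choose frames $u_k$ over $\gamma_k(x_0)$ with $u_k\to u_0$. The frame $\hat\gamma_k(u_0)$ lies in the same fiber as $u_k$. Hence $\sigma^l(u_k)$ belongs to the $D^l$-orbit of $\sigma^l(u_0)$, and it converges to $\sigma^l(u_0)$. Since the orbit map is open onto the orbit, there are $g_k\to e$ in $D^l$ with $\sigma^l(u_kg_k)=\sigma^l(u_0)$. Lemma \ref{lem:jets}(a) now gives $Y_k\to0$ with $\gamma_k(x_0)=\varphi^1_{Y_k}(x_0)$. We make the first replacement.

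\smallskip
\emph{Step 2: we may assume in addition that $A_k=\id$.} The algebraic group $H=\Is^{l+1}(x_0)$ acts on $J^l_{x_0}$ by push-forward. It preserves $K^l_{x_0}$, because $\sigma^{l+1}$ determines the differential of $\sigma^l$. So it preserves the image of $K^l_{x_0}$ in $J^m_{x_0}$, which Lemma \ref{lem:regular} identifies with $\kk$. This defines an algebraic representation
\[\lambda:H\to\GL(\kk),\qquad \lambda(j^{l+1}_{x_0}\gamma_k)=A_k^{-1}.\]
Note that $\lambda(h)$ depends only on the $(m+1)$-jet of $h$.

Let $\kk_0=\{Y\in\kk\mid Y(x_0)=0\}$. By Lemma \ref{lem:regular}(b), each element $\xi$ of the Lie algebra of $H$ has the same $(m+1)$-jet as a unique $Y\in\kk_0$, and
\begin{equation}\label{eq:lambda}
\lambda(\exp t\xi)=(\varphi^t_Y)_* .
\end{equation}
The group $\lambda(H)$ is closed in $\GL(\kk)$, and $A_k\to\id$ by Proposition \ref{prop:conj}. Hence $A_k^{-1}=\lambda(\exp\xi_k)$ with $\xi_k\to0$. By \eqref{eq:lambda}, $A_k^{-1}=(\varphi^1_{Y_k})_*$ with $Y_k\to0$ in $\kk_0$. We make the second replacement.

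Now the jets $j^{l+1}_{x_0}\gamma_k$ lie in the algebraic group $L=\ker\lambda$. By \eqref{eq:lambda}, the Lie algebra of $L$ corresponds to elements of the abelian algebra $\zz_0=\zz\cap\kk_0$. So every element of the identity component $L^0$ has the same $m$-jet as $\varphi^1_X$ for some $X\in\zz_0$.

\smallskip
\emph{Step 3: a displacement estimate for central fields.} Let $a$ be the rank of the distribution spanned by $\zz$. Choose $a$ elements of $\zz$ that are independent at $x_0$. They commute, so they are the coordinate fields $\partial_{y_1},\dots,\partial_{y_a}$ of a chart $(y,z)\in\R^a\times\R^{n-a}$ centered at $x_0$. Fix $\delta>0$ such that the box $Q_{3\delta}$ lies in this chart and has compact closure in $B$, where $Q_s=\{|y|<s,\ |z|<s\}$.

Every $X\in\zz$ is a combination of the $\partial_{y_i}$ and commutes with them. Hence
\[X=f_X(z)\cdot\partial_y,\qquad \varphi^1_X(y,z)=(y+f_X(z),z)\]
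for an $\R^a$-valued function $f_X$. The second formula holds when $(y,z)\in Q_\delta$ and $|f_X(z)|<\delta$. By Lemma \ref{lem:regular}(a), $\|X\|:=\sup_{|z|<\delta}|f_X(z)|$ is a norm on $\zz$.

\emph{Claim.} Let $\eta$ be a local automorphism on $Q_\delta$ with $|\eta-\id|\leq\varepsilon<\delta$. Suppose that $\eta$ has the same $m$-jet at $x_0$ as $\varphi^1_X$, where $X\in\zz_0$. Then $\|X\|\leq\varepsilon$, and $\eta=\varphi^1_X$ on $Q_\delta$.

We have $f_X(0)=0$. Let $\Omega$ be the connected component of $0$ in the set $\{z\mid |z|<\delta,\ |f_X(z)|<\delta\}$. By Lemma \ref{lem:jets}(b), $\eta=\varphi^1_X$ on $\{|y|<\delta\}\times\Omega$. Therefore $|f_X|\leq\varepsilon<\delta$ on $\Omega$. So $\Omega$ is both open and closed in the ball $\{|z|<\delta\}$, and the claim follows.

\smallskip
\emph{Step 4: conclusion.} The group $L$ has finitely many components. After splitting the sequence into finitely many subsequences and discarding finitely many terms, we may assume that all the jets $j^{l+1}_{x_0}\gamma_k$ lie in one component.

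By degree theory, $\gamma_j^{-1}\gamma_k$ is defined on $Q_\delta$ for large $j$ and $k$, and it converges uniformly to the identity as $j,k\to\infty$. Its $(l+1)$-jet at $x_0$ lies in $L^0$. The claim gives $X_{jk}\in\zz_0$ with
\[\gamma_k=\gamma_j\circ\varphi^1_{X_{jk}}\ \text{ on }Q_\delta,\qquad X_{jk}\to0\ \text{ as }j,k\to\infty .\]
For fixed large $j$, let $X_j'$ be a limit point of $X_{jk}$ as $k\to\infty$. Then $X'_j\to0$, and $\id=\gamma_j\circ\varphi^1_{X'_j}$ on $Q_\delta$. Hence $\gamma_j=\varphi^1_{-X_j'}$ on $Q_{\delta/2}$ for large $j$. Undoing the two replacements proves the proposition, with $V'=Q_{\delta/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $x_0\in U$ be as in Lemma \ref{lem:regular}. Choose small balls $V\Subset W\Subset U\cap O$ around $x_0$. Since $\psi$ is continuous and injective, degree theory gives $\psi_k(\bar V)\subset\psi_j(W)$ for large $j$ and $k$. Injectivity of $\psi$ on the compact set $\bar W$ then shows that $\psi_j^{-1}\psi_k\to\id$ uniformly on $V$ as $j,k\to\infty$.

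Apply Proposition \ref{prop:exp} to arbitrary sequences of pairs $(j,k)$ tending to infinity. We find that for all large $j$ and $k$
\[\psi_k=\psi_j\circ\varphi^1_{X_{jk}}\ \text{ on }V',\]
where $X_{jk}$ lies in a small compact neighborhood of $0$ in $\kk$. Fix $j$. Every subsequence of $(X_{jk})_k$ has a further subsequence that converges to some $X$. Along it, $\psi_k\to\psi_j\circ\varphi^1_X$ in the $C^\infty$ topology on $V'$, and this limit must be $\psi$. Hence $\psi$ is a local automorphism on $V'$, and the whole sequence converges smoothly there.

The points $x_0$ are dense, which proves the first statement. If $\psi$ is a diffeomorphism, the identity $\sigma\circ\hat\psi=\sigma$ extends from a dense set by continuity.
\end{proof}

For rigid structures, the convergence propagates from the dense set to every point.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p$ be as in the definition of rigidity, and put $F=F^{p+1}(M)$. A vector $\xi\in T_uF$ is a $(p+1)$-jet of a vector field. Its $p$-jet, read in the frame $u$, is an element $\theta(\xi)\in J^p_0T\R^n$. The form $\theta$ is invariant under all lifts $\hat\psi$. Choose a Euclidean norm on $J^p_0T\R^n$ and a Riemannian metric on the target of $\sigma^{p+1}$, and set
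\[|\xi|^2:=|\theta(\xi)|^2+|d\sigma^{p+1}(\xi)|^2 .\]
This is a Riemannian metric on $F$, because $K^{p+1}\to K^p$ is injective. The maps $\hat\psi_k:F|_U\to F$ are isometric open embeddings.

Let $\Omega\subseteq F|_U$ be the set of frames $u$ for which the sequence $\hat\psi_k(u)$ is relatively compact in $F$. By Theorem \ref{thm:finite}, $\Omega$ meets every component of $F|_U$.

Let $u_0\in F|_U$ lie in the closure of $\Omega$. Choose $s>0$ such that the closed ball $\bar B(u_0,4s)$ in $F|_U$ is compact, and choose $u\in\Omega$ at distance less than $s$ from $u_0$. Every path of length less than $3s$ that starts at $\hat\psi_k(u)$ stays in the compact set $\hat\psi_k(\bar B(u,3s))$. Suppose that $\hat\psi_k(u)\to w$ along a subsequence. Then the closed ball $\bar B(w,5s/2)$ in $F$ is compact, and it contains $\hat\psi_k(B(u,2s))$ for all large $k$ in the subsequence. Therefore $B(u,2s)\subseteq\Omega$. This ball is a neighborhood of $u_0$. So $\Omega$ is open and closed, and hence $\Omega=F|_U$.

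In normal coordinates, an isometry is given by its differential at the center. So every subsequence of $\hat\psi_k$ has a further subsequence that converges in the $C^\infty$ topology to a map $F|_U\to F$. This limit covers $\psi$. It follows that $\psi$ is smooth and that $\psi_k\to\psi$ in the $C^\infty$ topology. The differential of $\psi$ is invertible, since the limit takes frames to frames. Finally, $\sigma\circ\hat\psi=\sigma$ by continuity.
\end{proof}

\section{Proof of Theorem \ref{thm:cartan}}

We attach to each geometry a rigid structure of algebraic type that is preserved by its automorphisms. For $G$-structures we cannot simply pass to the Zariski closure of $G$, since that need not be of finite type; an example is $G=\operatorname{SL}_n(\Z)$.

Put $\mathcal J^0=TM$ and $\mathcal J^{r+1}=J^1\mathcal J^r$. The bundle $\mathcal J^r$ is associated with $F^{r+1}(M)$ by an algebraic representation. Hence a vector subbundle $R\subseteq\mathcal J^r$ is a structure of algebraic type of order $r+1$, with values in a Grassmannian. For $r\geq1$, the space $S^rT_x^*M\otimes T_xM$ lies in the kernel of $\mathcal J^r_x\to\mathcal J^{r-1}_x$. We denote its intersection with $R_x$ by $\mathfrak s_x$.

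\begin{lemma}\label{lem:symbol}
Suppose that $R\to TM$ is surjective, and that for some $j\geq1$ the prolongation $\mathfrak s_x^{(j)}$ vanishes for all $x$. Then $R$ is rigid.
\end{lemma}

\begin{proof}
Work in coordinates centered at $x$. An element of the kernel of $\Is^{r+j+2}(x)\to\Is^{r+j+1}(x)$ is represented by $\id+E$, where $E$ is a homogeneous polynomial map of degree $r+j+2$. This map moves a point $y$ by $O(|y|^{r+j+2})$. On the fiber $\mathcal J^r_y$ it acts by
\[Y\longmapsto Y+D^{r+1}E(y)(Y_0,\cdot,\dots,\cdot)+O(|y|^{j+2}),\]
where $Y_0\in T_yM$ is the projection of $Y$. The middle term is homogeneous of degree $j+1$ in $y$.

By assumption the map preserves the $(j+1)$-jet of $R$ at $x$. So the middle term lies in $R_x$ for all $y$ and all $Y\in R_x$. Since $Y_0$ is arbitrary, we get $E\in\mathfrak s_x^{(j+2)}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cartan}]
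It suffices to prove the conclusion of Theorem \ref{thm:main}. The analog of Corollary \ref{cor:lie} then follows as before, because the automorphism groups are Lie groups in the $C^\infty$ topology \cite{St,CS}.

(i) Let $\mathcal P\subseteq F^1(M)$ be the $G$-structure, and put
\[R=T\mathcal P/G\ \subseteq\ TF^1(M)/\GL_n(\R)=\mathcal J^1 .\]
This subbundle surjects onto $TM$, and $\mathfrak s_x$ is conjugate to $\g$. By Lemma \ref{lem:symbol} it is rigid. The maps $\psi_k$ preserve $R$. So by Theorem \ref{thm:main} they converge smoothly to $\psi$, and $\psi$ is a diffeomorphism onto its image. Since $\mathcal P$ is closed in $F^1(M)$, the limit preserves $\mathcal P$.

(ii) Let $(\mathcal G\to M,\omega)$ be the Cartan geometry. We use its adjoint tractor bundle $\mathcal A=\mathcal G\times_P\g$ and the natural surjection $\iota_0:\mathcal A\to TM$; see \cite[\S1.5]{CS}. On sections, viewed as equivariant maps $s:\mathcal G\to\g$, the tractor connection is
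\[\nabla s=ds+[\omega,s].\]
It defines a bundle map $\mathcal A\to J^1\mathcal A$. Define $\iota_{r+1}:\mathcal A\to\mathcal J^{r+1}$ inductively as the composition of this map with $J^1\iota_r$.

We claim that $\ker\iota_r=\mathcal G\times_P\p_r$, where
\[\p_0=\p,\qquad\p_{r+1}=\{A\in\p_r\mid[\g,A]\subseteq\p_r\}.\]
Indeed, let $s$ be a section with $\nabla s(x)=0$. Then $\iota_{r+1}(s(x))=0$ if and only if $s$ is tangent to the subbundle $\ker\iota_r$ at $x$. Over $x$ we have $ds=-[\omega,s]$, and the claim follows by induction.

The intersection of the $\p_r$ is an ideal of $\g$ contained in $\p$. Hence $\p_{r-1}=0$ for some $r\geq1$. The subbundle $R=\iota_r(\mathcal A)$ then surjects onto $TM$ and injects into $\mathcal J^{r-1}$. So $\mathfrak s_x=0$, and $R$ is rigid by Lemma \ref{lem:symbol}.

The construction is natural, so the maps $\psi_k$ preserve $R$. By Theorem \ref{thm:main} they converge smoothly to $\psi$, and $\psi$ is a diffeomorphism onto its image. Hence the induced maps of $\mathcal A\cong R$ converge smoothly to a vector bundle isomorphism over $\psi$. Since $\Ad$ is a closed embedding, $\mathcal G$ is a closed submanifold of the frame bundle of $\mathcal A$. So the lifts of $\psi_k$ to $\mathcal G$ converge smoothly as well. Their limit is $P$-equivariant and preserves $\omega$.
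\end{proof}

\section{Proof of Theorem \ref{thm:example}}

We construct a diffeomorphism whose iterates return to the identity in the $C^0$ topology while their derivatives become large everywhere.

\begin{proposition}\label{prop:f}
There is a real analytic diffeomorphism $f$ of $\T^6$ such that
\begin{enumerate}
\item[(a)] $\min_{x}\|Df^N(x)\|\to\infty$ as $|N|\to\infty$;
\item[(b)] some sequence of iterates of $f$ converges uniformly to a translation $h$ of order two.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $q_0=4$ and $q_{l+1}=4^{q_l}$. Let $T_l=q_{l+2}/q_l$. All these numbers are powers of two, and $T_l$ is divisible by $q_{l+1}$. For $l\geq1$ let $a_l=1/(lT_{l-1})$. Write $e(x)=e^{2\pi ix}$. In the following sums $l\geq1$, and congruences are modulo $2$. For $j=1,2$ define
\[\alpha_j=\sum_{l\equiv j}\frac1{q_l},\qquad u_j(x)=\sum_{l\equiv j}a_l\,e(q_lx),\qquad\beta=\sum_l\frac1{2T_l}.\]
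The functions $u_j$ are real analytic, since $a_l\leq q_l4^{-q_l}$. On $\T^6=(\R/\Z)^2\times(\C/\Z[i])^2$ set
\[f(x_1,x_2,w_1,w_2)=\big(x_1+\alpha_1,\ x_2+\alpha_2,\ w_1+\beta+u_1(x_1),\ w_2+u_2(x_2)\big).\]
For $N>0$, the iterate $f^N$ has the same form, with $N\alpha_j$, $N\beta$ and
\[u_j^N(x)=\sum_{l\equiv j}a_l\,s_l(N)\,e(q_lx)\]
in place of $\alpha_j$, $\beta$ and $u_j$. Here
\[s_l(N)=\sum_{t=0}^{N-1}e(t\theta_l),\qquad\theta_l=\sum_{i>l,\ i\equiv l}\frac{q_l}{q_i}\in\Big[\frac1{T_l},\frac2{T_l}\Big].\]
From $|s_l(N)|=|\sin\pi N\theta_l|/\sin\pi\theta_l$ we obtain
\begin{equation}\label{eq:s}
|s_l(N)|\leq\min\big(N,\ 2T_l\operatorname{dist}(N\theta_l,\Z)\big),\qquad|s_l(N)|\geq N/2\ \text{ if }N\leq T_l/4 .
\end{equation}
In particular, $|s_l(N)|\leq T_l$.

(a) Let $l$ be large, let $T_{l-1}/4\leq N\leq T_l/4$, and let $j\equiv l$. We have $\sum_{i\geq l+2}q_ia_i\leq q_la_l/4$, and $q_ia_iT_i=a_iq_{i+2}$. By \eqref{eq:s}, for every $x$,
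\[\frac{|(u^N_j)'(x)|}{2\pi}\ \geq\ \frac{q_la_lN}{2}-\frac{q_la_lN}{4}-\sum_{i\leq l-2}a_iq_{i+2}\ \geq\ \frac{q_l}{16\,l}-a_{l-2}q_l-l\,q_{l-1}.\]
The right side tends to infinity with $l$. This proves (a) for $N\to+\infty$. For $N\to-\infty$, note that $Df^N-\id$ has square zero, so the inverse of $Df^N$ is $\id-(Df^N-\id)$.

(b) Take $N=T_k$ and let $k\to\infty$. Then $T_k\alpha_j\to0$ and $T_k\beta\to\frac12$ modulo $1$. It remains to show that $u_j^{T_k}\to0$ uniformly.

The terms with $l>k$ contribute at most $\sum_{l>k}a_lT_k\leq2/(k+1)$. For $l\leq k$, consider the summands $T_kq_l/q_i$ of $T_k\theta_l$.
\begin{itemize}
\item Those with $i\leq k+1$ are integers.
\item The one with $i=k+2$ occurs only if $l\equiv k$. It equals $q_l/q_k$, which is an integer if $l=k$.
\item The remaining ones add up to at most $2q_{k+2}/q_{k+3}$.
\end{itemize}
By \eqref{eq:s},
\[|s_l(T_k)|\leq\frac{2q_{l+2}}{q_k}+\frac{4q_{k+2}^2}{q_{k+3}},\]
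where the first term is present only for $l\leq k-2$. This is at most $3$, and it tends to $0$ for fixed $l$. Since $\sum a_l<\infty$, dominated convergence gives $u_j^{T_k}\to0$. Hence $f^{T_k}$ converges uniformly to the translation $h$ of $w_1$ by $\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
By Proposition \ref{prop:f}(a), the group $\langle f\rangle\cong\Z$ acts properly on $F^1(\T^6)$. It is torsion-free, so it acts freely. The quotient $Z$ is a real analytic manifold with an action of $\GL_6(\R)$. The covering map $\sigma:F^1(\T^6)\to Z$ is a geometric structure of order one.

A $2$-jet in $\Is^2(x)$ with trivial $1$-jet acts on $T_uF^1(\T^6)$ and preserves the isomorphism $d_u\sigma$. So it acts trivially, which forces it to be trivial. Thus $\sigma$ is rigid.

If $\gamma$ is an automorphism, then $\hat\gamma(u)=\hat f^{N(u)}(u)$ for an integer $N(u)$. This integer is locally constant and $\GL_6(\R)$-invariant, hence constant. Therefore $\Aut(\T^6,\sigma)=\langle f\rangle$.

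This group is torsion-free, so it does not contain $h$. By Proposition \ref{prop:f}(b) it is not $C^0$-closed in $\Diff(\T^6)$. It is also countable, and it is not discrete in the $C^0$ topology because $f^{2T_k}\to\id$. So it is not a Lie group in that topology.
\end{proof}

\end{document}
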